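\documentclass[11pt,a4paper]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\Mm}{\mathcal{M}}
\newcommand{\acl}{\operatorname{acl}}
\newcommand{\Cb}{\operatorname{Cb}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\eps}{\varepsilon}
\setlist[enumerate]{label=(\roman*)}

\begin{document}

\begin{center}
{\LARGE\bf Incidence systems on algebraic curves\\[0.5ex] over large fields}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We show that the rational points of an ample family of curves on the square
of an algebraic curve interpret the base field, for every perfect large field
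satisfying a weak form of algebraic boundedness. This covers all perfect
henselian, perfect PAC, pseudo real closed and pseudo $p$-adically closed fields.
\end{abstract}

{\small\tableofcontents}

\section{Introduction}

A field can be recovered from the incidence relation between the points and
the lines of its affine plane \cite{artin}. Zilber's restricted trichotomy
predicts that lines play no special role, and that any sufficiently rich
algebraic family of curves will do. Over an algebraically closed field $k$
this is known. Rabinovich \cite{rab} treated curves in $\mathbb A^2$. Hasson
and Sustretov \cite{hs} proved that $(M(k),X(k))$ interprets $k$ for every
algebraic curve $M$ and every ample family $X$ of curves in $M^2$. Castle
\cite{castle} in characteristic $0$, and Castle, Hasson and Ye \cite{chy} in
general, then allowed $M$ to have any dimension. The last paper also covers
strongly minimal structures definable in algebraically closed valued fields.

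The construction from lines works over every field. Our purpose is to extend
the theorem of Hasson and Sustretov to fields that are not algebraically
closed. Over a real closed field, an interpretable field is provided by
o-minimal methods \cite{hop,ps}. We know of no earlier result for henselian
fields, or for pseudo algebraically closed (PAC) fields in general. The terms
used in the following statement are explained in Section~\ref{background}.

\begin{thm*}
Let $k$ be a field of one of the following kinds:
\begin{enumerate}
\item a perfect field with a non-trivial henselian valuation;
\item a perfect PAC field;
\item a pseudo real closed or pseudo $p$-adically closed field;
\item a large algebraically bounded field.
\end{enumerate}
Let $M$ be an algebraic curve over $k$ and let $X\subset M^2\times M^l$ be a
family of curves which is ample over $k$. Then $(M(k),X(k))$ interprets the
field $k$.
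\end{thm*}

Among the fields covered are the local fields of characteristic $0$ and their
algebraic extensions, the perfect hull of $F((t))$ for any field $F$, and the
fields of totally real and of totally $p$-adic algebraic numbers. The
structure carries no order, valuation or topology. It is stable only when $k$
is algebraically closed, by the theorem and \cite{jtwy}, so results on
strongly minimal structures apply to none of the other cases.

The four cases have a common proof. Theorem~\ref{main} holds for every
perfect large field that is \emph{existentially bounded}
(Definition~\ref{ebounded}). The statement fails over every imperfect field,
as we show at the end of the paper. We have not been able to decide whether
it holds for all perfect large fields. Existential boundedness is used once,
in Proposition~\ref{detect}.

The proofs in \cite{hs,castle,chy} recognize tangency by a drop in the number
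of intersection points. Over a general field the number of \emph{rational}
intersection points has no generic value, so a drop means nothing. Our
substitute, developed in Section~\ref{tangency}, is the following. Let $h$ be
a point missing from a definable curve $D$, and let $r$ be the largest number
of rational points that a generic curve through $h$ has on $D$. The set $F$
of points for which the corresponding number is at most $r$ may well be large.
But if a curve through $h$ attains the value $r$, then it meets $F$ in a
\emph{finite} set. Indeed, turning it slightly around another of its points
creates a new rational intersection near $h$ and destroys none. The idea of
detecting missing points by intersections goes back to \cite{ps2} and is
central in \cite{castle}. The calculus of branches that we use to produce such
points is modelled on \cite{hs}.

In Section~\ref{interp} we deduce that automorphisms of the incidence
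structure preserve algebraic dependence. The reconstruction theorem of Evans
and Hrushovski \cite{eh}, as extended by Gismatullin \cite{gis}, turns them
into field automorphisms, and compactness gives the interpretation. We do not
use the algebraically closed case, which is reproved along the way.

\section{Model-theoretic background}\label{background}

\subsection{Ample families}

Let $M$ be a reduced quasi-projective curve over $k$, possibly reducible. Let
$T\subset M^l$ and $X\subset M^2\times T$ be constructible sets defined over
$k$, with $\dim T=d$ and $\dim X_t\le1$ for all $t$.

\begin{defn}
The family $X$ is \emph{nearly faithful} if, for $t$ generic in any
$d$-dimensional component of $T$, each geometrically irreducible curve in
$X_t$ has infinite intersection with only finitely many $X_s$. It is
\emph{ample over $k$} if moreover $d\ge2$ and the Zariski closure of $X(k)$
has dimension $d+1$.
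\end{defn}

Over an algebraically closed field, every non locally modular reduct of a
curve defines such a family \cite[\S4.2]{hs}. We say that
$\Mm=(M(k),X(k))$ \emph{interprets $k$} if there are an $\Mm$-definable set
$U$ and a surjection $U\to k$, definable in the field $k$, such that the
pull-backs of equality, addition and multiplication are $\Mm$-definable.
Parameters are allowed. This property descends from any elementary extension
of $k$ to $k$.

We work in a special elementary extension $K$ of $k$ whose cardinality has
large cofinality, and from now on $\Mm=(M(K),X(K))$. A \emph{model} is a small
elementary subfield of $K$ containing $k$. Points are $K$-rational unless
stated otherwise.

Dimension and algebraic closure are always field-theoretic: $\acl_k(A)$ is the
algebraic closure of $k(A)$ in $\bar K$, and $\dim_k(a/A)$ is the
transcendence degree of $k(A,a)$ over $k(A)$. If $\dim_k(h/A)=1$, we write
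$\Cb(h/A)$ for the field of definition of the locus of $h$ over $\acl_k(A)$.
Comparing loci gives
\begin{equation}\label{cb}
\dim_k(h/A)=\dim_k(h/B)=\dim_k(h/AB)=1
\ \Longrightarrow\ \Cb(h/A)\subset\acl_k(B).
\end{equation}
So for nearly faithful $X$, if $\dim_kt=d$ and $h\in X_t$, then
\begin{equation}\label{nf}
\dim_k(h/B)=\dim_k(h/Bt)=1\ \Longrightarrow\ t\in\acl_k(B).
\end{equation}
By \eqref{cb}, each new independent generic point of a curve in $M^2$ lowers
the transcendence degree of its field of definition by one, until that field
becomes algebraic. In particular $d$ independent generic points of $X_t$ have
total dimension $2d$, and $t$ is algebraic over them. If $d\ge2$, such an
$X_t$ contains no horizontal or vertical line.

\subsection{Large fields and perturbations}

A field $k$ is \emph{large} if it is existentially closed in $k((\eps))$
\cite{pop}. This is an elementary property. It implies that an irreducible
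variety with a smooth rational point has a Zariski dense set of them. From now
on $k$ is perfect and large, and $p$ is its characteristic exponent.

For a model $L$, let $\Lambda_L$ denote the perfect hull of
$L[[\eps_1,\dots,\eps_n]]$, where $n$ depends on the context. It is a
henselian local ring with residue field $L$. It is a union of copies of
$L[[\eps_1,\dots,\eps_n]]\subset L((\eps_1))\cdots((\eps_n))$, so $L$ is
existentially closed in its fraction field. We may therefore embed $\Lambda_L$
in $K$ over $L$, and we always do so.

A \emph{perturbation} of a subfield $E\subset L$ is a homomorphism
$E\to\Lambda_L$ which reduces to the identity. A perturbation \emph{of a tuple
$a$ over $E$} is the image of $a$ under a perturbation of $E(a)$ fixing $E$. A
set is \emph{Diophantine over $E$} if it is existentially definable in the
field $K$ with parameters in $E$. The next lemma is standard; compare
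\cite{fehm,wy}.

\begin{lemma}\label{perturb}
\begin{enumerate}
\item A perturbation of $E$ extends to $L$. The extension is unique on
elements algebraic over $E$, and may take a transcendence basis of $L/E$ to
arbitrary lifts.
\item Perturbations over $E$ preserve membership in sets Diophantine over $E$.
\item Let $a$ be a tuple from $M(K)$ whose entries $a_1,\dots,a_n$ form a
transcendence basis of $E(a)/E$. Let $B$ be a small field and $\sigma$ a
permutation of $M(K)$. There is a perturbation $a'$ of $a$ over $E$ such that
each of the tuples $(a_i')_{i\le n}$ and $(\sigma a'_i)_{i\le n}$ is
algebraically independent over $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), lift a transcendence basis, extend to the perfect hull, and apply
Hensel's lemma. For (ii), extend the perturbation to witnesses, which can be
found in $L$. For (iii), take $L\supset B$ of larger cardinality and add
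$c_i\eps_i$ to a coordinate of $a_i$. Choose the $c_i\in L^\times$
successively, so that $\sigma a_i'$ avoids the algebraic closure of $B$ and
the preceding $\sigma a_j'$.
\end{proof}

We will also use the following description of Taylor expansions. Let $w$ be
algebraic over $E(u)$ but not over $E$. Let $q\in p^{\mathbb Z}$ be maximal
such that $w$ is separable over $E^{\mathrm{perf}}(u^q)$. Then
$dw/d(u^q)\ne0$, so the perturbation $u\mapsto u+\eps$ over $E$ gives
\begin{equation}\label{taylor}
w\mapsto w+w_1\eps^q+w_2\eps^{2q}+\cdots,\qquad w_1\neq0 .
\end{equation}

\subsection{Existentially bounded fields}

\begin{defn}\label{ebounded}
The field $k$ is \emph{existentially bounded} if the following holds in all
its elementary extensions. Whenever $Y,Y'$ are Diophantine over a subfield
$E\supset k$ and $Y\setminus Y'$ is finite, the points of $Y\setminus Y'$ are
algebraic over $E$.
\end{defn}

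\begin{prop}\label{examples}
All fields listed in the introduction are perfect, large and existentially
bounded.
\end{prop}

\begin{proof}
For largeness see \cite{pop}. An algebraically bounded field \cite{vdd} is
perfect, and satisfies Definition~\ref{ebounded} for all finite definable
sets. Perfect PAC fields are algebraically bounded \cite{ch}. In the two
remaining cases, let $a\in Y\setminus Y'$ be non-algebraic over $E$. We show
that $Y\setminus Y'$ is infinite.

\emph{Henselian fields.} We may assume that $K$ is sufficiently saturated as a
valued field. Take a small elementary valued subfield $L\supset E(a)$, and the
finest coarsening of the valuation that is trivial on $L$. It is non-trivial
and henselian. Its residue field $R\supset L$ is perfect and henselian, hence
large. As in Lemma~\ref{perturb}(i), a section of the residue map defined on a
subfield of $R$ extends to $R$. A perfect large field is existentially closed
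in every extension having a rational place onto it \cite[Theorem~17]{kuh}. So
every section $R\to K$ preserves existential formulas and their negations.
One section is the identity on $L$. Hence all sections over $E$ take $a$ into
$Y\setminus Y'$, and they take it to infinitely many points.

\emph{Pseudo real closed and pseudo $p$-adically closed fields.} These are the
fields of characteristic $0$ over which a smooth geometrically irreducible
variety has a point as soon as it has one in each real (respectively
$p$-adic) closure. (In this paragraph and the next $p$ is a fixed prime.) Both
classes are elementary \cite{prestel,jarden}. Enlarging $E$, assume that the
locus $U$ of $a$ over $E$ is a curve. Write $Y'\cap U$ as the image of $V(K)$.
After stratifying $V$ and shrinking $U$, the curve $U$ is smooth and the map
factors as $V\to U'\to U$, where the second arrow is finite \'etale and the
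first has smooth geometrically irreducible fibres. Let $a_1,\dots,a_m$ be the
rational points of $U'$ over $a$. For each $i$ there is a closure $K_i$ with
$V_{a_i}(K_i)=\emptyset$. Since $a_i$ is generic over $E$, quantifier
elimination in $K_i$ shows that the same holds throughout a neighbourhood of
$a_i$ in $U'(K_i)$.

By Hensel's lemma there is a connected \'etale neighbourhood $(Z,z_*)$ of $a$
over $K$ such that $Z(K)$ maps into $Y$ and $U'\times_UZ\cong U'_a\times Z$.
Points of $Z(K)$ that are close to $z_*$ in every $K_i$ map into
$Y\setminus Y'$. If $m=0$ we are done. Otherwise it suffices to find such
points, different from $z_*$ and arbitrarily close to it. Let $f$ be a
function on the smooth completion of $Z$ whose only pole is $z_*$. Then $z$ is
as close to $z_*$ as required once $f(z)$ lies outside certain bounded sets
$B_i\subset K_i$. Using sums of squares, or the form $x^2+py^2$, find $c\in K$
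with $jc\notin B_i-B_i$ for $1\le i,j\le m$. The equations
$f(z_j)=f(z_0)+jc$ have a solution in $Z(K((\eps)))$, hence in $Z(K)$. Each
$B_i$ contains at most one of the $m+1$ values $f(z_j)$, so some $z_j$ is as
required.
\end{proof}

\section{Tangency}\label{tangency}

For the rest of the proof $k$ is perfect, large and existentially bounded,
and $X$ is ample over $k$.

\subsection{Two pencils}

Choose a point $(P,t_0)\in X$ of dimension $d+1$ over $k$. Perturbing $P$ over
$k(t_0)$ gives further independent generic points of $X_{t_0}$. The members of
$X$ passing through $d-2$ of them form a nearly faithful family of dimension
$2$. By Lemma~\ref{perturb} it is ample over any model containing these
points. We replace $k$ by such a model, and so \emph{assume that $d=2$}.

Fix $t_0$ and points $P=(P_1,P_2)$, $P'=(P_1',P_2')$ of $X_{t_0}$ with
$\dim_k(P,P')=4$. Let $k_0$ be a model containing them. Consider the
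one-dimensional sets
\[
S=\{t: P\in X_t\},\qquad S'=\{t:P'\in X_t\}.
\]
If $s\in S$ is not algebraic over $k(P)$, then $\dim_k(P,s)=3$. Thus
$\dim_ks=2$ and $P$ is a generic point of $X_s$.

Each of the three projections of $X\cap(M\times M\times S)$ that forget one
factor has only finitely many infinite fibres over $\bar K$. For the factor
$S$ this follows from \eqref{nf}. For the other two it holds because only
finitely many $X_s$, $s\in S$, contain a horizontal or vertical line. Remove
these fibres and call the result $W$. Define $W'$ from $S'$ in the same way.
Both relations are constructible and $\Mm$-definable over $k_0$. In $W$
(respectively $W'$) each of the three entries is algebraic over the other two
and $k(P)$ (respectively $k(P')$). The point $(P',t_0)$ has dimension $2$ over
$k(P)$, so it lies in $W$. Likewise $(P,t_0)\in W'$.

\subsection{Operations on branches}

Put $o=P_2$ and fix a local parameter of $M$ at $o$, defined over $k_0$. For a
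model $L\supset k_0$, it identifies the maximal ideal of $\Lambda_L$ with a
subset of $M(K)$. We call the points obtained in this way \emph{infinitesimals}.

\begin{defn}
An element $f(x_1,\dots,x_n)$ of the maximal ideal of $\Lambda_{k_0}$ is
\emph{realized} if there is a morphism of $k_0$-varieties $V\to M^{n+1}$ such
that
\begin{enumerate}
\item the image $\Gamma_f$ of $V(K)$ is $\Mm$-definable over $k_0$;
\item in every point of $\Gamma_f$ the last entry is algebraic over $k_0$ and
the other entries;
\item $(x_1,\dots,x_n,f)$ lifts to a $\Lambda_{k_0}$-point of $V$.
\end{enumerate}
\end{defn}

We use the same word for maps between formal neighbourhoods of other smooth
$k_0$-points of $M$, $S$ or $S'$. Realized series are closed under
composition. By (iii), every $k_0$-homomorphism $\Lambda_{k_0}\to K$ takes
$(x,f)$ into $\Gamma_f$. To \emph{adjoin a constant} $e$ is to replace $k_0$
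by a model containing a copy of the perfect hull of $k_0[[e]]$. After doing so
we may substitute $e$ for a variable in the series realized so far.

\begin{prop}\label{operations}
After enlarging $k_0$ there are $q\in\{1,p,p^2,\dots\}$ and realized series
$\oplus,\ominus,m,\pi$ in $k_0[[x,y]]$ such that
\begin{enumerate}
\item $x\oplus0=x$, $0\oplus y=y$ and $(x\ominus y)\oplus y=x$;
\item $m(x,y)=\kappa(x)y+O(y^2)$, where $\kappa\in k_0[[x^q]]$ has order $q$;
\item $\pi(x,y)$ is $x^qy$ times a unit.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Perturb $(P,t_0)\in W'$ over $k(P')$, moving $P_1$ by $x$ and $t_0$ by
$u$. Then $o$ moves by a series $A(x,u)$. By \eqref{taylor}, $A$ is a power
series in suitable Frobenius powers of $x$ and $u$, and both of its linear
coefficients are non-zero. Use $A(x,0)$ and $A(0,u)$ as coordinates at
$P_1\in M$ and $t_0\in S'$. These changes of coordinates and their inverses
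are realized by $W'$. In the new coordinates $A$ becomes $\oplus$, and solving
$W'$ for its first entry realizes $\ominus$. We keep the new coordinate at
$P_1$.

(ii) Perturb $t_0$ by $u$ over $k(P)$, that is, along $S$. The branch of the
perturbed curve at $P$ is the graph of a power series $R(u,x)$ in $x$, with
$R(u,0)=0$ and $R(0,x)=x$. It is realized by $X\cap(M^2\times S)$ with the
vertical lines removed. The Taylor coefficients of $X_{t_0}$ at $P$ are not
all algebraic over $k(P)$, since $t_0$ is not. Apply \eqref{taylor} to those
that are not, and replace $u$ by the smallest of the Frobenius powers that
occur. Then $R\in k_0[[u,x]]$ and
\[
R(u,x)\ominus x=\kappa_1(x)u+O(u^2),\qquad \kappa_1\ne0,\quad\kappa_1(0)=0 .
\]
Adjoin a constant $e$ and put $n(u,x)=R(u,x\oplus e)\ominus(x\oplus e)$. The
series $n(u,0)=\kappa_1(e)u+\cdots$ has a compositional inverse $\iota(y)$.
This inverse is realized, because $W$ recovers the parameter $\iota(y)$ from
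the point $(e,y\oplus e)$ of the curve. Put
\[
m(x,y)=n(\iota(y),x)\ominus y .
\]
Then $m(0,y)=0$ and $\kappa(x)=\kappa_1(x\oplus e)/\kappa_1(e)-1$. Let $q$ be
the largest power of $p$ with $\kappa_1\in k_0[[x^q]]$. The derivative of
$\kappa_1$ with respect to $x^q$ is a non-zero series, so it does not vanish at
$e$. Hence $\kappa$ is as required.

(iii) Adjoin another constant $e'$. The series $\chi(x)=m(e',x)$ is realized,
and its slope $c$ is neither zero nor a root of unity. Suppose that $w(x,y)$ is
realized and divisible by $xy$, and that its coefficient of $y$ has order $q$
in $x$. The series $m$ is an example. If $w$ itself has order $j<q$ in $x$,
replace it by
\[
w(\chi(x),y)\ominus\chi^{\circ j}(w(x,y)).
\]
The coefficient of $x^j$ cancels. The coefficient of $y$ still has order $q$,
its leading term being multiplied by $c^q-c^j$. After finitely many steps we
obtain $\pi$.
\end{proof}

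The model $k_0$ is now fixed, and \emph{$\dim$ and $\acl$ without a subscript
are taken over $k_0$}. Write $\pi(x,y)=\gamma(y)x^q+O(x^{q+1})$. Realized
series are algebraic, so $\gamma$ is an algebraic series of order $1$. For an
infinitesimal $a$ put $\bar a=\gamma(a)$; it is interalgebraic with $a$.

Call a model $L\supset k_0$ \emph{closed} if each of its finite subsets lies
in a model $L'\supset k_0$ such that $L$ contains a copy of $\Lambda_{L'}$ in
one variable.

\begin{lemma}\label{polynomials}
Let $L$ be closed and let $\Phi=A+BY$ with $A,B\in L[Z_1^q,\dots,Z_n^q,Y^q]$.
By substituting infinitesimals from $L$ for some variables of a realized
series, one can obtain a series in $a_1,\dots,a_n,y,x$ of the form
\[
G(a,y,x)=c\,\Phi(\bar a,\bar y)\,x^N+O(x^{N+1}),\qquad c\in L^\times .
\]
\end{lemma}

\begin{proof}
Take $\Lambda_{L'}\subset L$, with variable $\eps$, such that $L'$ contains the
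coefficients of $\Phi$. The series $\pi(x,a_i)$, $\pi(x,y)$ and $\pi(x,\eps)$
have order $q$ in $x$. Their leading coefficients are $\bar a_i$, $\bar y$ and
a constant. If $z$ is one of these series, then $H\mapsto\pi(z,H)$ raises the
order of $H$ by $q^2$. Up to a non-zero constant, it multiplies the leading
coefficient by $\bar a_i^q$, $\bar y^q$ or $1$. Starting from $\pi(x,\eps)$ or
$\pi(x,y)$, we obtain each monomial of $\Phi$, up to a non-zero constant, as
the leading coefficient of a series of one common order $N$.

The series $\kappa$ is a bijection of the maximal ideal of $\Lambda_{L'}$.
So by applying $m(e,\cdot)$ we can multiply a leading coefficient by any
element of this ideal. Taking for $c$ a high power of $\eps$, we can thus give
each monomial its coefficient in $c\Phi$. Add the results using $\oplus$.
\end{proof}

\subsection{A family of test curves}

In positive characteristic all members of a pencil can be tangent to a given
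curve. To avoid this we need a family in which \emph{every} component depends
on at least three parameters. For $t\in T$ and $c=(t_2,t_3,t_4)\in T^3$, put
$b=(t,c)$. Let $C_b$ be the set of $(x,y)\in M^2$ for which there are
$u,u',u'',v,z$ with
\begin{gather*}
(u,x)\in X_t,\qquad (u',x)\in X_{t_2},\qquad (u',v)\in X_{t_3},\\
(u,v,z)\in W',\qquad (u'',o,z)\in W',\qquad (u'',y)\in X_{t_4}.
\end{gather*}
This family is $\Mm$-definable and Diophantine over $k_0$. If $\dim c=6$, then
$v$ is algebraic over $(x,c)$, so
\begin{equation}\label{interalg}
(x,y)\text{ and }(u,x)\text{ are interalgebraic over }c .
\end{equation}

\begin{lemma}\label{test}
\begin{enumerate}
\item If $x,y$ are infinitesimals, possibly from different rings, and
$\dim(x,y)=2$, then $(x,y)\in C_b$ for some $b$ with $\dim b=8$.
\item Let $\dim b=8$ and $g\in C_b$. Then $\dim(g/b)\le1$. If equality holds,
then $t\in\acl(c,\Cb(g/b))$ and $\dim\Cb(g/b)\ge3$.
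\end{enumerate}
\end{lemma}

\begin{proof}
(i) Perturbing $(P,t_0)$ over $k$ gives points $(P_1,x,t_x)$ and $(P_1,y,t_y)$
of $X$ of dimension $3$ over $k$. The defining relations of $C_b$ hold for
\[
u=u'=u''=P_1,\quad v=o,\quad z=t_3=t_0,\quad t=t_2=t_x,\quad t_4=t_y .
\]
Over a model containing these points, move $u,u',v$ by three independent
variables. This determines perturbations of $z$ and $u''$. Extend to
$t,t_2,t_3,t_4$ separately by Lemma~\ref{perturb}, using one new variable for
each. The resulting configuration has dimension $9$ and is algebraic over
$(b,x)$. Hence $\dim b=8$.

(ii) Write $g=(x,y)$. All witnesses, and $y$, are algebraic over $(b,x)$. The
claim about $t$ follows from \eqref{interalg} and \eqref{nf}, and it gives
$\dim\Cb(g/b)\ge2$. Suppose that equality holds. Take three independent
conjugates over $\acl(b)$, in $\bar K$, of $g$ and its witnesses. Index them by
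$i=1,2,3$, and put $h_i=(u_i,v_i)$ and $\mathbf x=(x_1,x_2,x_3)$.

The field $\Cb(g/b)$ is algebraic over $(g_1,g_2)$, so
$y_3\in\acl(\mathbf x,y_1,y_2)$ and $z_3\in\acl(t_4,\mathbf x,z_1,z_2)$. The
$z_i$ are algebraic over $k(P',t,t_2,t_3,\mathbf x)$, and
$(t,t_2,t_3,\mathbf x)$ is independent from $k_0(t_4)$ over $k$. Therefore,
with $E=k(\mathbf x,h_2)$,
\begin{equation}\label{z3}
z_3\in\acl_k(E,P',z_1).
\end{equation}
Two independent generic points of $X_t$ have dimension $4$ over $c$, and two
of $X_{t_3}$ have dimension $4$ over $t_2$. It follows that
$\dim_k(h_i,h_j/\mathbf x)=4$ for $i\ne j$, and that $t$ and $u_3$ are algebraic
over $E(h_1)$. The point $P'$ has dimension $2$ over $E(h_1,h_3)$.

Since $v_3$ is algebraic over $k(P',u_3,z_3)$, \eqref{z3} gives
$h_3\in\acl_k(E,P',h_1)$, and so $h_3\in\acl_k(E,h_1)$. Thus $h_1$ and $h_3$
are interalgebraic over $E$. The points $h_1,P'$ are independent generic
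points of $X_{z_1}$ over $E(z_1)$, so
\[
\dim_k(h_3/Ez_1)=\dim_k(h_3/Ez_1P')=1 .
\]
By \eqref{z3} and \eqref{nf}, applied to $h_3\in X_{z_3}$, we get
$z_3\in\acl_k(E,z_1)$. Applying \eqref{nf} to $P'\in X_{z_3}$ now gives
$z_3\in\acl_k(z_1)$. So $h_1,h_3,P'$ all lie on curves defined over
$\acl_k(z_1)$, and $\dim_k(h_1,h_3,P')\le5$. But this dimension is $6$.
\end{proof}

\subsection{Counting rational intersections}\label{counting}

In this subsection $h$ is a pair of infinitesimals with $\dim h=2$. We let
$D\subset M^2$ be the fibre at a tuple $w$ of a set which is both
$\Mm$-definable and Diophantine over $k_0$. We let $E$ be a small field
containing $k_0(h,w)$, and assume:
\begin{enumerate}[label=(\alph*)]
\item $\dim(g/h)>\dim(g/E)$ for all $g\in D$; in particular $h\notin D$;
\item for every sufficiently large model $L$, the set $D$ contains a point
$h(\eps)$ over the one-variable ring $\Lambda_L$ which reduces to $h$.
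\end{enumerate}

Fix $c\in T^3$ with $\dim(c/E)=6$. Call $t$ \emph{good} if $h\in C_{(t,c)}$ and
$t\notin\acl(E,c)$. Let $t$ be good and $b=(t,c)$. By \eqref{interalg}, and
because $\dim X=3$,
\[
\dim b=8,\qquad\dim(h/b)=1,\qquad\dim(b/h)=\dim(b/E)=7 .
\]
In particular $b$ is independent from $E$ over $h$.

\begin{lemma}\label{persist}
Let $t$ be good and $b=(t,c)$. Then $D\cap C_b$ is finite. Let
$L\supset E(b)$ be a model, and let $b'$ be a perturbation of $b$ over $k_0$ in
the one-variable ring $\Lambda_L$. Then every point of $D\cap C_b$ is the
reduction of a point of $D\cap C_{b'}$.
\end{lemma}

\begin{proof}
Let $g\in D\cap C_b$. If $g\in\acl(b,h)$, then $g$ is independent from $E$ over
$h$, contrary to (a). Hence $\dim(g/b)=\dim(g/bh)=1$. By Lemma~\ref{test},
$\Cb(g/b)\not\subset\acl(h)$.

If $g\in\acl(E)$, then $\dim(g/h)=\dim(g/bh)=1$, which contradicts \eqref{cb}.
So (a) gives $\dim(g/E)=1$ and $\dim(g/h)=2$. If $g\notin\acl(E,b)$, then
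\eqref{cb} puts $\Cb(g/b)$ inside $\acl(E)\cap\acl(b)\subset\acl(h)$. Thus
$g\in\acl(E,b)$, and $D\cap C_b$ is finite by saturation. Moreover
$\dim(b/Eg)=6=\dim(b/hg)$, so $b$ is independent from $E$ over $(h,g)$.

We claim that
\begin{equation}\label{meet}
\acl(b,g)\cap\acl(E,g)=\acl(g).
\end{equation}
An element $\ell$ of the left side lies in $\acl(h,g)$. If
$\ell\notin\acl(g)$, then $\dim(h/g\ell)=1=\dim(h/bg)$. By \eqref{cb},
$\Cb(h/b)\subset\acl(g,\ell)$, a field of dimension $3$. This is impossible,
since $\dim\Cb(h/b)\ge3$ and $g\notin\acl(b)$.

Put $E_1=\acl(b)\cap L$ and $E_2=\acl(E)\cap L$. These fields are perfect, and
the loci of $g$ over them are distinct curves, smooth at $g$. Choose \'etale
coordinates $\xi,\eta\in k_0(g)$ on $M^2$ such that $\xi$ is separating on both
curves. Let $f_{i,j}\in E_i(g)$ be the $j$-th Taylor coefficient of $\eta$ with
respect to $\xi$ along the $i$-th curve. Let $e$ be least with
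$f_{1,e}\ne f_{2,e}$. By \eqref{meet}, $f_{1,j}=f_{2,j}\in\acl(g)$ for $j<e$.

The given perturbation extends to $E_1$. Extend it further, and extend the
identity of $E_2$, to lifts $\varphi_i:E_i(g)\to\Lambda_L[[u]]$ with
$\varphi_i(\xi)=\xi+u$. Each value of $\varphi_i$ has its coefficients in some
complete ring $L[[\eps^{1/p^n}]]$. The series
$\Delta=\varphi_1(\eta)-\varphi_2(\eta)$ reduces to a series of order $e$. By
Weierstrass preparation it has exactly $e$ zeros of positive valuation in the
algebraic closure, counted with multiplicity.

Let $u_0$ be one of them, and let $\psi_i$ be $\varphi_i$ evaluated at $u_0$.
The maps $\psi_1,\psi_2$ agree on $k_0(\xi,\eta)$ and reduce to the identity.
By the uniqueness in Hensel's lemma, they agree on $g$ and on $f_{1,j}=f_{2,j}$
for $j<e$. The Taylor coefficients of $\Delta$ at $u_0$ are
$\psi_1(f_{1,j})-\psi_2(f_{2,j})$, so $u_0$ has multiplicity $e$. It is
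therefore the only zero, and it lies in the perfect ring $\Lambda_L$. Thus the
$\psi_i$ are perturbations, and $\psi_1(g)=\psi_2(g)\in C_{b'}\cap D$ by
Lemma~\ref{perturb}.
\end{proof}

Put $\nu(t)=|D\cap C_{(t,c)}|$, counting $K$-rational points only. Suppose that
a good parameter exists. By Lemma~\ref{persist} and compactness, $\nu$ has a
finite maximum $r$ on good parameters. The $t$ with $h\in C_{(t,c)}$ and
$\nu(t)>r$ are algebraic over $E(c)$, so their number $N$ is finite. Then $h$
belongs to
\[
F=\{h'\in M^2:\text{ at most $N$ parameters $t$ satisfy }
h'\in C_{(t,c)}\text{ and }\nu(t)>r\}.
\]

\begin{lemma}\label{finite}
If $t$ is good and $\nu(t)=r$, then $F\cap C_{(t,c)}$ is finite.
\end{lemma}

\begin{proof}
Put $b=(t,c)$. By saturation it suffices to show that no $h'\in C_b$ outside
$\acl(E,b)$ belongs to $F$.

First, $t\in\acl(c,h,h')$. Otherwise $t$ and $h'$ are independent over $(c,h)$,
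so $\Cb(h'/b)\subset\acl(c,h)$ by \eqref{cb}. Lemma~\ref{test} then gives
$t\in\acl(c,h)$, which is false. Consequently
$\dim(h,h'/c)=\dim(t,h,h'/c)=4$.

Take a large model $L\supset E(b,h')$ and $h(\eps)$ as in (b). Since $h$ is
generic over $k_0(c,h')$, the assignment $h\mapsto h(\eps)$ is a perturbation
over this field. Extend it to $t\mapsto t'$. The curve $C_{(t',c)}$ contains
$h'$ and $h(\eps)$. By Lemma~\ref{persist} it also contains $r$ points of $D$
whose reductions are distinct and different from $h$. So $\nu(t')>r$. In
particular $t'\ne t$, so $t'$ is not $L$-rational. The $L$-definable set of
parameters $t''$ with $h'\in C_{(t'',c)}$ and $\nu(t'')>r$ is therefore
infinite, and $h'\notin F$.
\end{proof}

We can now state the main technical result.

\begin{prop}\label{detect}
Under assumptions {\rm(a)} and {\rm(b)}, $\dim(\sigma h/\sigma w)\le1$ for
every $\sigma\in\Aut(\Mm/k_0)$.
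\end{prop}

\begin{proof}
By Lemmas~\ref{test}(i) and \ref{perturb}(iii), we can choose $c$ such that
$\dim(c/E)=6$, a good parameter exists, and
$\dim(\sigma c/\sigma w,\sigma h)=6$. Take a good $t$ with $\nu(t)=r$. The
conditions $h\in C_{(t,c)}$ and $\nu(t)\ge r$ are Diophantine over $E(c)$. So
after perturbing $t$ we may also assume that
$\sigma t\notin\acl(\sigma w,\sigma h,\sigma c)$. For $b=(t,c)$ this gives
\[
\dim(\sigma b,\sigma h/\sigma w)\ge7+\dim(\sigma h/\sigma w).
\]
By Lemma~\ref{finite}, $\sigma h$ lies in the finite set $\sigma(F\cap C_b)$.
This set is defined from $\sigma w,\sigma b$ by the same $\Mm$-formula that
defines $F\cap C_b$ from $w,b$. It is therefore a difference of two sets
Diophantine over $k_0(\sigma w,\sigma b)$. Existential boundedness gives
$\sigma h\in\acl(\sigma w,\sigma b)$. Since $\sigma b\in T^4$, the left side
above is at most $8$.
\end{proof}

\section{Interpretation of the field}\label{interp}

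Call $\sigma\in\Aut(\Mm/k_0)$ \emph{admissible} if the expansion $(K,\sigma)$
is again special. By the uniqueness of special models, two tuples with the same
$\Mm$-type over a model containing $k_0$ are conjugate under an admissible
automorphism fixing that model. Put $\lambda=|k_0|^{\aleph_0}$.

\subsection{Preservation of algebraic dependence}

Let $L$ be a closed model. Let $(a,y)=(a_1,\dots,a_n,y)$ be infinitesimals
lying in one ring $\Lambda_{L'}$ with $L'\supset L$, and let $y\ne o$. We call
$(a,y)$ \emph{simple over $L$} if $\bar y$ is separably algebraic over
$L(\bar a_1^q,\dots,\bar a_n^q)$. The next proof expresses such a dependence as
a tangency between two branches.

\begin{lemma}\label{two}
Let $(a,y)$ and $(a',y')$ be simple over $L$, with $\dim(y,y')=2$. If
$\sigma\in\Aut(\Mm/k_0)$ preserves $M(L)$, then
$\dim(\sigma y,\sigma y'/L,\sigma a,\sigma a')\le1$.
\end{lemma}

\begin{proof}
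There is a polynomial $\Phi$ as in Lemma~\ref{polynomials} such that $\bar y$
is a simple root of $\Phi(\bar a,Y)$. For $q=1$ use the minimal polynomial. For
$q>1$ separability gives $\bar y\in L(\bar a^q)[\bar y^q]$, and we clear
denominators. Let $G$ be the resulting series, of order $N$ in $x$. Define $G'$
and $N'$ from $(a',y')$ in the same way. Iterating $\pi(x,x)$ gives a non-zero
realized series $\theta(x)$ of order greater than $N$ and $N'$. We regard
$\theta$ as taking values near $P_1$.

Choose perturbations $s,s'\in S$ of $t_0$ that are independent over
$E_0=L(a,y,a',y')$, and such that $\sigma s,\sigma s'$ are independent over
$L(\sigma a,\sigma y,\sigma a',\sigma y')$. Let $D$ be the set of $(v,v')$ for
which there are $x,z,r,r'$ with
\begin{gather*}
(x,z)\in\Gamma_\theta,\qquad(a,v,x,r)\in\Gamma_G,\qquad
(a',v',x,r')\in\Gamma_{G'},\\
(z,r,s)\in W,\qquad(z,r',s')\in W .
\end{gather*}
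The parameter tuple $w$ of $D$ consists of $a,a',s,s'$ and the points of $M(L)$
used in $G$ and $G'$. We verify the assumptions of Section~\ref{counting} for
$h=(y,y')$ and $E=E_0(s,s')$.

If $g\in D$ has witness $x$, then $s,s'\in\acl(E_0,g,x)$. Hence
\[
2+\dim(g/E)\le\dim(g,x/E_0)\le1+\dim(g/h),
\]
which gives (a).

For (b), the branch of $X_s$ at $P$ is the graph of a power series $R_s$
without constant term. Over a large model consider the equation
$G(a,y+\eta,x)=R_s(\theta(x))$ in the variables $\eta,x$. After division by
$x^N$ it becomes
\[
c\,\Phi(\bar a,\gamma(y+\eta))+O(x)=0 .
\]
The first term has a simple zero at $\eta=0$, so there is a solution $\eta(x)$
with $\eta(0)=0$. Define $\eta'(x)$ likewise. The triple
$(\theta(\eps),R_s(\theta(\eps)),s)$ has dimension $2$, so it lies in $W$, and
the same holds for $s'$. Thus $(y+\eta(\eps),y'+\eta'(\eps))\in D$.

Proposition~\ref{detect} gives $\dim(\sigma h/\sigma w)\le1$. The lemma follows
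from the independence of $\sigma s,\sigma s'$.
\end{proof}

\begin{prop}\label{dependence}
For every admissible $\sigma$ there is a model $L\supset k_0$ with
$|L|\le\lambda$ such that $\sigma$ preserves $M(L)$, and
$\dim(\sigma s/L)=\dim(s/L)$ for all finite tuples $s$ from $S$.
\end{prop}

\begin{proof}
Taking the union of a countable chain, choose a closed model $L$ of cardinality
at most $\lambda$ with $(L,\sigma)\prec(K,\sigma)$.

Suppose first that $(a,y)$ is simple over $L$. We claim that
$\sigma y\in\acl(L,\sigma a)$. In $(K,\sigma)$, let $(a',y')$ realize over
$L(a,y)$ a coheir of the type of $(a,y)$ over $L$. Then $(a',y')$ is simple,
and $(a',y',\sigma a',\sigma y')$ is algebraically independent from
$(a,y,\sigma a,\sigma y)$ over $L$. If the claim failed, these two tuples would
contradict Lemma~\ref{two}.

Next let $(a,y)$ be infinitesimals in one ring over $L$, with $y\ne o$ and
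$y\in\acl(L,a)$. Choose $y_1$ in that ring with $\bar y_1=\bar y^{p^j}$, where
$j$ is so large that both $(a,y_1)$ and $(y,y_1)$ are simple. Then $\sigma y_1$
is algebraic over $L(\sigma a)$ and over $L(\sigma y)$, but not over $L$. By
exchange, $\sigma y\in\acl(L,\sigma a)$.

Finally let $s_0,\dots,s_n\in S$ be non-algebraic over $L$, with
$s_0\in\acl(L,s_1,\dots,s_n)$. Perturb $P$ along each $X_{s_i}$, within one
ring, to get $(u_i,v_i,s_i)\in W$. As in Lemma~\ref{perturb}(iii), arrange that
the $u_i$ are independent over $L(s_0,\dots,s_n)$ and the $\sigma u_i$ over
$L(\sigma s_0,\dots,\sigma s_n)$. Let $a_i$ be the infinitesimal with
$(u_i,a_i,t_0)\in W'$. Then $a_i$ is interalgebraic with $u_i$, and $v_i$ is
interalgebraic with $s_i$ over $u_i$. The same holds after applying $\sigma$,
which preserves $W$ and $W'$. Apply the preceding paragraph to $v_0$, over all
the $a_i$ and $v_1,\dots,v_n$. It shows that $\sigma s_0$ is algebraic over
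$L(\sigma s_1,\dots,\sigma s_n)$ and the $\sigma u_i$. By independence the
$\sigma u_i$ can be omitted. The same argument applies to $\sigma^{-1}$.
\end{proof}

\subsection{Field automorphisms}

\begin{fact}[{\cite[Theorem~4.2]{gis}, extending \cite{eh}}]\label{geometry}
Let $K$ be a perfect field of transcendence degree at least $5$ over a
relatively algebraically closed subfield $L$. Let $\mathcal G$ be the set of
algebraic closures of the fields $L(x)$, $x\in K\setminus L$. Every permutation
of $\mathcal G$ that preserves the transcendence degree of finite subsets is
induced by an automorphism of $K$ preserving $L$.
\end{fact}

\begin{lemma}\label{tau}
For $\sigma$ and $L$ as in Proposition~\ref{dependence}, there is
$\tau\in\Aut(K)$ preserving $L$ such that $\acl(L,\sigma s)=\acl(L,\tau s)$ for
all $s\in S$.
\end{lemma}

\begin{proof}
All dimensions in this proof are over $L$. A \emph{line} is a field
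$\acl(L,s,s')$ of dimension $2$ with $s,s'\in S$. By
Proposition~\ref{dependence}, $\sigma$ permutes the lines. Every
$x\in K\setminus L$ lies on a line independent over $x$ from any given small
set: perturb $t_0$ along $S$ so that a local parameter takes the values $\eps$
and $x\eps$.

Take three lines through $x$, independent over $x$, and let
$\ell_1,\ell_2,\ell_3$ be their images. Any two of these have dimension $3$,
and all three have dimension $4$. They have a common point, by the argument of
Ingleton and Main \cite{im}. Namely, \eqref{cb} gives
$\dim(\ell_3/\ell_1\cap\ell_2)=1$, so $\ell_1\cap\ell_2$ has dimension $1$ and
is contained in $\ell_3$. This field is invariant under $\Aut(\bar K/K)$, so it
contains an element of $K\setminus L$ and belongs to $\mathcal G$. Call it
$x^\sigma$. Any two lines through $x$ can be completed to independent triples
by the same two lines. Hence $x^\sigma$ lies on the image of every line
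through $x$.

Given $x_1,\dots,x_n$, take a line through each, independently over
$(x_1,\dots,x_n)$. These lines have total dimension $n+\dim(x_1,\dots,x_n)$.
Their images have total dimension at most
$n+\dim(x_1^\sigma,\dots,x_n^\sigma)$. The same construction for $\sigma^{-1}$
gives the inverse map, so the two dimensions are equal. Apply
Fact~\ref{geometry}. For $s\in S$ non-algebraic over $L$, the lines
$\acl(L,s,s')$ show that $\acl(L,s)$ is taken to $\acl(L,\sigma s)$.
\end{proof}

The configuration in the next lemma comes from \cite{eh}.

\begin{lemma}\label{rigid}
Let $x,y$ be algebraically independent over a field $E$. Suppose that each of
$x,\ y,\ x+y,\ xy,\ x+xy$ is interalgebraic over $E$ with the same expression in
$x',y'$. Then $(x',y')=(x^r,y^r)$ for some $r\in p^{\mathbb Z}$. If the
assumption also holds for $x+\alpha y$, where $\alpha\in E$ is transcendental
over the prime field, then $r=1$.
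\end{lemma}

\begin{proof}
Assume that $E$ is algebraically closed. After applying a power of Frobenius to
$(x',y')$, both entries are separable over $E(x,y)$, and $dx'/dx$ and $dy'/dy$
are not both zero. Algebraically dependent elements have linearly dependent
differentials. From $x+y$ we get $dx'/dx=dy'/dy$. From $xy$ we then get
$x'/x=y'/y$. This ratio $c$ is algebraic over both $E(x)$ and $E(y)$, so
$c\in E$. From $x+xy$ we get $c(1+y)=1+cy$, so $c=1$. In the last assertion,
$x+\alpha^{1/r}y$ and $x+\alpha y$ are dependent, which forces
$\alpha^r=\alpha$.
\end{proof}

The model $L$ depends on $\sigma$. We remove this dependence by naming more
constants. Put
\[
Y_1=\{x:\exists s\ (x,P_2',s)\in W\},\qquad
Y_2=\{y:\exists s\ (P_1',y,s)\in W\}.
\]
Since $(P',t_0)$ is a generic point of $W$ over $k(P)$, the set $Y_i$ contains
all perturbations of $P_i'$. Perturb $(P',t_0)$ repeatedly over $k(P_1')$ to get
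points $(P_1',y_i,b_i)\in X$ for $i<\lambda^+$. We do this so that
$y_i\in Y_2$ is non-algebraic over $k_0$, and the $b_i$ are independent of
dimension $2$ over $k_0$. Let $k_1\supset k_0$ be a $\lambda^+$-saturated model
containing these points. Define
\[
\mu=\{x\in Y_1\setminus M(k_1):\text{ for every $i$ there is $y\in Y_2$ with }
(x,y)\in X_{b_i}\}.
\]
This set is type-definable in $\Mm$ over $k_1$. It contains every non-trivial
perturbation of $P_1'$ in a ring $\Lambda_L$ with $L\supset k_1$. To see this,
perturb $(P_1',y_i)$ along $X_{b_i}$; the second entry stays in $Y_2$ by
Lemma~\ref{perturb}(ii).

\begin{prop}\label{automorphism}
For every admissible $\sigma$ fixing $M(k_1)$ pointwise, there is
$\tau\in\Aut(K/k_1)$ such that $\acl(\sigma x)=\acl(\tau x)$ for all
$x\in\mu$.
\end{prop}

\begin{proof}
Take $L$ and $\tau$ from Lemma~\ref{tau}, and let $x\in k_1\setminus L$. There
are infinitely many pairs $(s,s')\in S^2$ on which the local parameter used
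above has ratio $x$. By saturation more than $\lambda$ of them are
$k_1$-rational. So $x$ lies on two distinct lines fixed by $\sigma$, and
$\tau x$ is interalgebraic with $x$ over $L$. Apply Lemma~\ref{rigid} to pairs
from $k_1$ that are independent over $L$. It shows that $\tau$ agrees with a
single power of Frobenius on $k_1\setminus L$, and hence on $k_1$. Composing
with its inverse, we may assume that $\tau$ fixes $k_1$.

Now $\rho=\tau^{-1}\sigma$ is an automorphism of $\Mm$ over $k_1$, and
$\rho s\in\acl(L,s)$ for $s\in S$. Since $\rho$ preserves $W$, we also have
$\rho x\in\acl(L,x)$ for $x\in Y_1\cup Y_2$.

Let $x\in\mu$. As $|L|\le\lambda$, some $b=b_i$ has dimension $2$ over $L(x)$.
Choose $y\in Y_2$ with $h=(x,y)\in X_b$. Then $h$ is a generic point of $X_b$,
so $\dim(b/h)=1$. It follows that $y\notin\acl(L,x)$ and $\dim(b/Lh)=1$. Thus
$b$ is independent from $L$ over $h$. The point $\rho h$ lies on $X_b$ and is
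algebraic over $L(h)$, so it is independent from $b$ over $h$. If
$\rho h\notin\acl(h)$, then \eqref{nf} gives $b\in\acl(h)$, a contradiction.
Therefore
\[
\rho x\in\acl(x,y)\cap\acl(L,x)=\acl(x).
\]
As $\rho x\notin M(k_1)$, the points $\rho x$ and $x$ are interalgebraic. Apply
$\tau$.
\end{proof}

\subsection{Proof of the main theorem}

Together with Proposition~\ref{examples}, the following result gives the
theorem stated in the introduction.

\begin{thm}\label{main}
Let $k$ be a perfect, large and existentially bounded field. Let $M$ be an
algebraic curve over $k$ and let $X\subset M^2\times M^l$ be ample over $k$.
Then $(M(k),X(k))$ interprets $k$.
\end{thm}

\begin{proof}
It suffices to show that $\Mm$ interprets $K$. Fix $\alpha\in k_1$
transcendental over the prime field. For $x,y\in\bar K$ independent over
$k_1$, put
\[
j(x,y)=(x,\ y,\ x+y,\ xy,\ x+xy,\ x+\alpha y).
\]
Say that $z\in\mu^6$ \emph{codes} $(x,y)$ if each entry of $z$ is
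interalgebraic over $k_1$ with the corresponding entry of $j(x,y)$. By
Lemma~\ref{rigid}, $z$ codes at most one pair. If it codes $(x,y)$, put
$f(z)=x$. By uniqueness, $x$ and $y$ lie in the perfect hull of $k_1(z)$, hence
in $K$. They are given by expressions depending only on the locus of $z$ over
$k_1$. For $\sigma,\tau$ as in Proposition~\ref{automorphism}, the tuple
$\sigma z$ codes $(\tau x,\tau y)$, so
\begin{equation}\label{equivariant}
f(\sigma z)=\tau f(z).
\end{equation}

Let $\xi$ be a local parameter at $P_1'$, defined over $k_0$. Consider the
tuples $z\in\mu^6$ with $\xi(z)=j(x,y)$ for some $x,y$ independent over $k_1$.
They form a set that is type-definable in $K$ over $k_1$. Let $Q$ be the set of
all tuples having the same $\Mm$-type over $k_1$ as one of them. By compactness
$Q$ is type-definable in $\Mm$. By the preceding paragraph every element of $Q$
codes a pair, and so has dimension exactly $2$ over $k_1$. By compactness
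again, only finitely many loci occur. Hence $f|_Q$ is the restriction of a
function definable in the field $K$ over $k_1$.

The set $f(Q)$ contains every non-zero element of the maximal ideal of any
$\Lambda_L$ with $L\supset k_1$. So the map
\[
\Psi:Q^3\to K,\qquad\Psi(z_1,z_2,z_3)=\frac{f(z_1)-f(z_2)}{f(z_3)}
\]
is surjective: for $c\in L$ use the values $c\eps+\eps^2$, $\eps^2$ and $\eps$.
Extend $\Psi$ to a function on $M(K)^{18}$ definable in $K$ over $k_1$.

Consider the pull-backs by $\Psi$ of equality, addition and multiplication. By
\eqref{equivariant}, whether a tuple from $Q^3$ satisfies one of these
relations depends only on its $\Mm$-type over $k_1$. By compactness, the three
relations agree on $Q^3$ with $\Mm$-definable ones. By compactness once more,
they agree with them on some $\Mm$-definable set $U\supset Q^3$. Then
$\Psi:U\to K$ is the required interpretation.
\end{proof}

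\begin{rem}
The proof uses only that $X(k)$ is a Diophantine subset of a nearly faithful
family of dimension $d\ge2$, with Zariski closure of dimension $d+1$. So the
theorem holds for every such subset. Over a model complete field, such as
$\mathbb R$ or $\mathbb Q_p$, all definable subsets are Diophantine.
\end{rem}

\begin{rem}
The conclusion fails over every imperfect field $k$. Take $a\in k\setminus k^p$
and $q=p^2$. Let $M$ be the disjoint union of four affine lines with
coordinates $x,y,s,t$, and let $X$ be given by
\[
y=x^q+as^q+a^2t^q+a^3x^qs^q .
\]
This family, with parameters $(s,t)$, is ample over $k$. The elements
$1,a,a^2,a^3$ are linearly independent over $k^q$, so $X(k)$ is the graph of an
injection from the product of three of the lines into the fourth. Such a
structure is interpretable in a pure set, and so interprets no infinite field.
\end{rem}

\end{document}
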